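\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand\nat{\mathbb{N}}
\newcommand\Cl{\mathcal C}
\newcommand\Sober{\mathcal S}
\newcommand\Hoare{\mathcal H}
\newcommand\eqdef{\mathrel{\overset{\mathrm{def}}{=}}}
\newcommand\diff{\smallsetminus}

\title{Well-Quasi-Ordered Hereditary Classes of Graphs\\
  Need Not Be Better-Quasi-Ordered}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
  Pouzet asked whether a hereditary class of finite graphs that is
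  well-quasi-ordered (wqo) by the induced subgraph relation must be
  better-quasi-ordered (bqo).  We show that the answer is negative.
  There are continuum many hereditary classes that are wqo and not bqo,
  and whose proper hereditary subclasses are all bqo.  One of them is
  the class of power graphs of Lozin, Razgon and Zamaraev.  There are
  also counterexamples made of bipartite graphs, and of posets of
  height two.

  We compute the stature of these classes using results of
  Goubault-Larrecq and Laboureix.  A cofinal family of proper closed
  subsets shows that they are wqo and bounds their stature, which turns
  out to be exactly $\omega^{\omega^\omega}$.  The obstruction to being
  bqo is an infinite antichain in their sobrification.

  The same construction shows that the number of unlabelled $n$-vertex
  graphs in a wqo hereditary class need not be bounded by an
  exponential, which answers another question of Pouzet.  That number
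  can exceed $(n!)^{\varepsilon_n}$ for any prescribed sequence
  $\varepsilon_n$ that tends to $0$.  In particular, a wqo hereditary
  class can have unbounded twin-width.
\end{abstract}

\section{Introduction}
\label{sec:intro}

A class of finite graphs is \emph{hereditary} if it contains all the
induced subgraphs of its members.  It is \emph{well-quasi-ordered}
(\emph{wqo}) if, in every infinite sequence of its members, some graph
is isomorphic to an induced subgraph of a later one.  Equivalently, it
has no infinite strictly decreasing sequence of hereditary subclasses.
This leaves open the possibility of infinitely many pairwise
incomparable subclasses.  For abstract orders, that possibility was
realized by Rado \cite{Rado}, who found a wqo whose downwards-closed
subsets are not wqo under inclusion.  Nash-Williams \cite{NW65,NW68}
introduced the stronger notion of \emph{better-quasi-order}
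(\emph{bqo}), which does not have this defect, and the classical wqos of
combinatorics have one after the other been shown to be bqo.

Pouzet asked whether every wqo hereditary class of finite graphs, or
more generally of finite relational structures of a given finite
signature, is bqo; see his survey \cite{Pouzet:survey}, and \cite{OPZ}.
The difficulty lies in heredity.  It is easy to represent Rado's order
by graphs: assign cycles of distinct lengths to its elements, and map
each element to the disjoint union of the finitely many cycles assigned
to the elements below it.  But the hereditary closure of the result
contains those cycles, and they form an infinite antichain.  A second
question of Pouzet's \cite{Pouzet:profile} is quantitative.  The
\emph{profile} of a class counts its $n$-element members up to
isomorphism, and he asked whether the profile is bounded by an
exponential when the class consists of the finite substructures of some
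structure and is wqo.

Our aim is to answer both questions in the negative, already for graphs.
We know of no earlier answer to either.  We associate a hereditary class
$\Cl_w$ with every infinite word $w$ of a certain kind, which we call a
\emph{ruler word}.  The class $\Cl_w$ is wqo, it is not bqo, and all its
proper hereditary subclasses are bqo (Theorem~\ref{thm:main}).  For
suitable $w$, its profile exceeds any prescribed function of the form
$(n!)^{o(1)}$ (Theorem~\ref{thm:profile}).

We also compute the stature of $\Cl_w$, using results of
Goubault-Larrecq and Laboureix \cite{GLL}.
They view a wqo as a Noetherian space, and analyze it through its closed
subsets and its irreducible closed subsets.  They measure it by its
\emph{stature}, the ordinal rank of the poset of proper closed subsets,
which they bound by exhibiting a cofinal family of closed subsets built
from simpler spaces.  In our setting the closed subsets are the
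hereditary subclasses.  We find a cofinal family whose members are
described by multisets of multisets over finite sets.  That family shows
that $\Cl_w$ is wqo, and leads to the exact value of its stature
(Theorem~\ref{thm:stature}).  Each member of the family is bqo, but there
is an infinite antichain of irreducible closed subsets that is spread
across the whole family.

The closest earlier work is due to Lozin, Razgon and Zamaraev
\cite{LRZ}.  Their \emph{power graphs} are obtained from the path on
$1, \ldots, n$ by joining any two integers of the same $2$-adic
valuation.  They proved that the hereditary closure of those graphs is
wqo and has unbounded clique-width, which settled a question of
Daligault, Rao and Thomass\'e \cite{DRT}.  That class is the simplest of
our classes $\Cl_w$, and our proof that $\Cl_w$ is wqo extends theirs,
with the same distinction between long and short stretches of the path.
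The use of uniformly recurrent words to produce wqo classes goes back to
Pouzet, see \cite{Pouzet:survey,OPZ}.  What we add is the failure of the
bqo property, which already occurs for power graphs, the value of the
stature, and the results on profiles.

\subsection{Outline}

Section~\ref{sec:prelim} lists the facts that we use about statures and
bqos.  We define ruler words and their graphs in
Section~\ref{sec:ruler}, and we prove a rigidity lemma on which all our
lower bounds rest.  Section~\ref{sec:closed} deals with the proper closed
subsets of $\Cl_w$, and Section~\ref{sec:irred} with its irreducible
closed subsets; together they answer the first question.  We compute the
stature of $\Cl_w$ in Section~\ref{sec:stature}, and we answer the second
question in Section~\ref{sec:profile}.  Section~\ref{sec:bip} adapts the
first answer to bipartite graphs and to posets.
Section~\ref{sec:conc} lists some remaining problems.

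\section{Preliminaries}
\label{sec:prelim}

\subsection{Closed sets and statures}

We give every poset $P$ its Alexandroff topology, so that \emph{closed}
means downwards-closed.  We write $\Hoare_0 P$ for the set of closed
subsets of $P$, ordered by inclusion.  The irreducible closed subsets are
the non-empty directed closed subsets.  They form a subposet $\Sober P$
of $\Hoare_0 P$, the \emph{sobrification} of $P$.  The poset $P$ is wqo
if and only if $\Hoare_0 P$ is well-founded.  In that case, the
\emph{stature} $||P||$ is the ordinal rank of the element $P$ in
$\Hoare_0 P$.  It coincides with the maximal order type of $P$
\cite[Section~3]{GLL}.

We write $P^\circledast$ for the poset of finite multisets of elements of
$P$.  There, $\mu \leq \mu'$ means that the elements of $\mu$, counted
with multiplicity, can be mapped injectively to larger or equal elements
of $\mu'$.  Natural product of ordinals is written $\otimes$.

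\begin{fact}
  \label{fact:stature}
  Let $P$ and $Q$ be wqo posets, and $n \in \nat$.
  \begin{enumerate}
  \item Subsets of $P$, and images of $P$ under monotonic maps, are wqo
    and have stature at most $||P||$
    \cite[Lemma~5.3, Corollary~5.7]{GLL}.
  \item If ${(F_i)}_{i \in I}$ is a family of closed subsets of $P$ that
    is \emph{cofinal}, meaning that every proper closed subset lies in
    some $F_i$, then $||P|| \leq \sup_{i \in I} (||F_i||+1)$
    \cite[Proposition~5.9]{GLL}.
  \item $P \times Q$ is wqo, and $||P \times Q|| = ||P|| \otimes ||Q||$
    \cite{dJP}, \cite[Theorem~10.9]{GLL}.
  \item $P^\circledast$ is wqo.  If $P$ has $n$ elements, then
    $||P^\circledast|| = \omega^n$.  If $||P|| = \omega^n$, then
    $||P^\circledast|| = \omega^{\omega^n}$ \cite{vdMRW},
    \cite[Section~14]{GLL}.
  \end{enumerate}
\end{fact}

\subsection{Better-quasi-orders}

We will not need the definition of bqos, only the following standard
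properties \cite{NW65,NW68,Marcone}.

\begin{fact}
  \label{fact:bqo}
  \begin{enumerate}
  \item Finite posets are bqo.  The class of bqo posets is closed under
    subsets, images under monotonic maps, finite products, and the
    operation $P \mapsto P^\circledast$.
  \item If $P$ is bqo, then $P$ and $\Hoare_0 P$ are wqo.  In
    particular, $\Sober P$ has no infinite antichain.
  \end{enumerate}
\end{fact}

All our comparisons between posets will take the following form.

\begin{lemma}
  \label{lemma:compare}
  Let $P$ be a wqo poset, $Q$ be a poset, and $Z$ be a set.  Let
  $c \colon Z \to P$ and $g \colon Z \to Q$ be maps such that $g$ is
  surjective and $c (z) \leq c (z')$ implies $g (z) \leq g (z')$.  Then
  $Q$ is wqo and $||Q|| \leq ||P||$.  If $P$ is bqo, then so is $Q$.
\end{lemma}
\begin{proof}
  By antisymmetry, $c (z) \mapsto g (z)$ is a well-defined map from the
  subset $c (Z)$ of $P$ onto $Q$.  It is monotonic, so
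  Fact~\ref{fact:stature}~(1) and Fact~\ref{fact:bqo}~(1) apply.
\end{proof}

\subsection{Graphs}

Graphs are simple and undirected.  An \emph{embedding} is an injective
map between vertex sets that preserves adjacency and non-adjacency.  We
write $H \leq H'$ if there is an embedding of $H$ into $H'$.  Finite
graphs are taken up to isomorphism, so that $\leq$ is a partial ordering
and the hereditary classes are its closed sets.  The \emph{profile}
$\varphi_\Cl (n)$ of a class $\Cl$ is the number of its members with $n$
vertices.

\section{Ruler words}
\label{sec:ruler}

Let $w = w_1 w_2 \cdots$ be an infinite word.  A \emph{factor} of $w$ is
a non-empty finite word of the form $w_i w_{i+1} \cdots w_j$.  By a
\emph{letter}, we always mean one that occurs in $w$.

\begin{definition}[Ruler word]
  \label{defn:ruler}
  The word $w$ is a \emph{ruler word} if:
  \begin{enumerate}[label=(R\arabic*)]
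  \item $w_i \neq w_{i+1}$ for every $i$;
  \item every factor occurs in all sufficiently long factors;
  \item there are infinitely many letters, and for every $m \in \nat$
    there is a finite set $\Sigma_m$ of letters such that any two
    distinct positions of $w$ with letters outside $\Sigma_m$ are at
    distance more than $m$.
  \end{enumerate}
\end{definition}

Our main examples are Toeplitz words, in the sense of Jacobs and Keane
\cite{JK}, on an infinite alphabet.

\begin{example}
  \label{exa:toeplitz}
  For each $j \in \nat$, let ${(c_j (k))}_{k \in \nat}$ be a periodic
  sequence.  Every positive integer $i$ can be written uniquely as
  $2^j (2k+1)$.  We call $j$ the \emph{level} of $i$, and we let
  $w_i \eqdef (j, c_j (k))$.  This defines a ruler word.

  Indeed, exactly one of $i$ and $i+1$ has level $0$, which gives (R1).
  If $p$ is a common period of $c_0, \ldots, c_J$, then translation by
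  $2^{J+1} p$ preserves the letter at every position of level at most
  $J$.  Hence every factor recurs with bounded gaps, which gives (R2).
  For (R3), we take for $\Sigma_m$ the set of letters $(j, c_j (k))$
  with $2^j \leq m$.  The positions of all other letters are multiples
  of the least power of $2$ that exceeds $m$.
\end{example}

We fix a ruler word $w$, and sets $\Sigma_m$ as in (R3).  Let $G_w$ be
the graph on the positive integers in which two distinct vertices $i$ and
$j$ are adjacent if and only if $|i-j|=1$ or $w_i = w_j$.

\begin{definition}[$\Cl_w$]
  \label{defn:class}
  The hereditary class $\Cl_w$ consists of the finite induced subgraphs
  of $G_w$.
\end{definition}

When all the sequences $c_j$ of Example~\ref{exa:toeplitz} are constant,
$\Cl_w$ is the hereditary closure of the power graphs of \cite{LRZ}.

It is convenient to describe the members of $\Cl_w$ without reference to
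their location in $G_w$.  A \emph{family} is a finite list $U$ of factors
of $w$, repetitions being allowed.  The vertices of the graph $G (U)$ are
the positions of the words of $U$, different words of the list having
disjoint sets of positions.  Two vertices are \emph{consecutive} if they
are neighbouring positions of the same word.  Two distinct vertices are
adjacent in $G (U)$ if they are consecutive or carry the same letter.
Note that $G (U)$ is unchanged if we reorder $U$, or if we rename its
letters injectively.

\begin{lemma}
  \label{lemma:families}
  The members of $\Cl_w$ are exactly the graphs $G (U)$, where $U$ is a
  family.
\end{lemma}
\begin{proof}
  The maximal intervals of a finite set $F$ of positions spell a family
  $U$, and $G (U)$ is the subgraph of $G_w$ induced by $F$.  Conversely,
  every factor occurs infinitely often, by (R2).  Given a family, we can
  therefore choose disjoint occurrences of its words, with a gap between
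  any two of them, and let $F$ be their union.
\end{proof}

The graph $G (U)$ does not record which of its edges come from equal
letters.  This information can be recovered if every letter is repeated
often enough.  We call a family \emph{padded} if each letter that occurs
in it occurs at least four times.  For every family $U$, we obtain a
padded family $U^+$ by adding four copies of the one-letter word $a$, for
each letter $a$ that occurs in $U$.

\begin{lemma}[Rigidity]
  \label{lemma:rigid}
  Let $U$ and $U'$ be families, with $U$ padded, and let $f$ be an
  embedding of $G (U)$ into $G (U')$.
  \begin{enumerate}
  \item Two vertices $x$ and $y$ carry the same letter if and only if
    $f (x)$ and $f (y)$ do.  Hence $f$ induces an injective map from the
    letters of $U$ to those of $U'$.
  \item The map $f$ sends each word of $U$ onto an interval of a single
    word of $U'$, either preserving or reversing the order of positions.
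  \end{enumerate}
\end{lemma}
\begin{proof}
  We first claim that, in the graph of any family, all the vertices of a
  clique $K$ of size at least $4$ carry the same letter.  Otherwise, let
  $K_1$ be the set of vertices of $K$ that carry one of its letters, and
  $K_2 \eqdef K \diff K_1$.  Both sets are non-empty, and every vertex
  of $K_1$ is consecutive to every vertex of $K_2$.  Consecutiveness
  defines a disjoint union of paths.  Therefore $K_1$ and $K_2$ have at
  most two elements each, and cannot both have two.  This contradicts
  $|K| \geq 4$.

  (1) The vertices of $G (U)$ with a given letter form a clique of size
  at least $4$.  By the claim, their images share a letter.  If two
  different letters of $U$ were sent to the same letter in this way,
  then their occurrences would together form a clique in $G (U)$, since
  $f$ preserves non-adjacency.  The claim excludes this.

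  (2) Consecutive vertices $x$ and $y$ are adjacent, and carry different
  letters by (R1).  By (1), $f (x)$ and $f (y)$ are adjacent and carry
  different letters, so they are consecutive.  The conclusion follows
  since $f$ is injective.
\end{proof}

\section{Proper closed subsets}
\label{sec:closed}

For $m \geq 1$, let $\Cl_{w,m}$ be the set of graphs $G (U)$ such that
all the words of $U$ have length at most $m$.  Deleting a vertex removes,
shortens or splits a word, so $\Cl_{w,m}$ is closed.

\begin{lemma}
  \label{lemma:cofinal}
  The family ${(\Cl_{w,m})}_{m \geq 1}$ is cofinal in $\Cl_w$.
\end{lemma}
\begin{proof}
  Let $\mathcal D$ be a proper closed subset of $\Cl_w$, and let
  $H \in \Cl_w \diff \mathcal D$.  There is a prefix $u$ of $w$ such
  that $H \leq G (u)$.  By (R2), there is an $m \geq 1$ such that $u$
  occurs in every factor of length more than $m$.  If a family $U$
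  contains such a factor, then $H \leq G (u) \leq G (U)$, so
  $G (U) \notin \mathcal D$.  Therefore
  $\mathcal D \subseteq \Cl_{w,m}$, by Lemma~\ref{lemma:families}.
\end{proof}

\begin{proposition}
  \label{prop:bounded}
  For every $m \geq 1$, $\Cl_{w,m}$ is bqo, and
  $||\Cl_{w,m}|| < \omega^{\omega^\omega}$.
\end{proposition}
\begin{proof}
  Let us call the letters outside $\Sigma_m$ \emph{high}.  By (R3), a
  factor of length at most $m$ has at most one position with a high
  letter.  Let $A$ be the set of words of length at most $m$ on
  $\Sigma_m$.  Let $B$ be the set of words of length at most $m$ on
  $\Sigma_m \cup \{*\}$ with exactly one occurrence of the new symbol
  $*$.  Both sets are finite, and we order them by equality.

  Let $U$ be a family whose words have length at most $m$.  The words of
  $U$ without a high letter form a multiset $\nu \in A^\circledast$.
  For each high letter $a$ that occurs in $U$, the words of $U$ that
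  contain $a$ form a multiset $\mu_a \in B^\circledast$, once $a$ is
  replaced with $*$.  Let $M$ be the multiset of all the $\mu_a$, and
  \[
    c (U) \eqdef (\nu, M) \in A^\circledast \times
    (B^\circledast)^\circledast.
  \]
  Assume that $c (U) \leq c (U')$, and mark the data of $U'$ with
  primes.  Then $\nu$ is a sub-multiset of $\nu'$, and there is an
  injective map $\sigma$ from the high letters of $U$ to those of $U'$
  such that $\mu_a$ is a sub-multiset of $\mu'_{\sigma (a)}$ for every
  $a$.  After renaming each $a$ as $\sigma (a)$ and reordering, $U$
  becomes a sublist of $U'$.  Hence $G (U) \leq G (U')$.

  The poset $A^\circledast \times (B^\circledast)^\circledast$ is bqo by
  Fact~\ref{fact:bqo}.  By Fact~\ref{fact:stature}, its stature is
  $\omega^{|A|} \otimes \omega^{\omega^{|B|}} = \omega^{\omega^{|B|} +
    |A|} < \omega^{\omega^\omega}$.  We conclude by
  Lemma~\ref{lemma:compare}.
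\end{proof}

\begin{corollary}
  \label{corl:wqo}
  Every proper closed subset of $\Cl_w$ is bqo, and $\Cl_w$ is wqo.
\end{corollary}
\begin{proof}
  The first claim follows from Lemma~\ref{lemma:cofinal} and
  Proposition~\ref{prop:bounded}.  An infinite strictly decreasing
  sequence of closed subsets of $\Cl_w$ would lie, from its second term
  on, inside a proper closed subset.  That is impossible, since the
  latter is wqo.
\end{proof}

\section{Irreducible closed subsets}
\label{sec:irred}

We now build an infinite antichain in $\Sober \Cl_w$.  The idea is to
take a factor that begins and ends with the same letter, and to mark that
letter by repeating it many times.  A long factor absorbs any given short
factor together with any given number of marks, and this is why $\Cl_w$
is wqo.  But no single factor can absorb unboundedly many marks.

We define letters $a_k$, factors $v_k$ and numbers $d_k$ by induction on
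$k \geq 1$, starting from $d_0 \eqdef 0$.  We pick a letter $a_k$ outside
$\Sigma_{d_{k-1}}$.  Since $a_k$ occurs infinitely often, there is a
factor $v_k$ of length at least $2$ that begins and ends with $a_k$.  We
let $d_k$ be the length of $v_k$ minus $1$.  By (R3):
\begin{equation}
  \label{eq:far}
  \text{distinct occurrences of $a_k$ in $w$ are at distance more than
    $d_{k-1}$.}
\end{equation}
In particular, $d_0 < d_1 < d_2 < \cdots$.

For $\ell \in \nat$, let $U_{k,\ell}$ be the family $(v_k)^+$, extended
with $\ell$ more copies of the one-letter word $a_k$, and let
$H_{k,\ell} \eqdef G (U_{k,\ell})$.  Since
$H_{k,0} \leq H_{k,1} \leq \cdots$, the set
\[
  I_k \eqdef \{H \mid H \leq H_{k,\ell} \text{ for some } \ell \in \nat\}
\]
is an irreducible closed subset of $\Cl_w$.

\begin{proposition}
  \label{prop:antichain}
  For all distinct $i, k \geq 1$, the graph $H_{i, d_k}$ is in $I_i$ and
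  not in $I_k$.  Hence the sets $I_k$ form an infinite antichain in
  $\Sober \Cl_w$.
\end{proposition}
\begin{proof}
  Let $i, k \geq 1$, and assume that $f$ embeds $H_{i,d_k}$ into some
  $H_{k,\ell}$.  We show that $i=k$.  The family $U_{i,d_k}$ is padded,
  so Lemma~\ref{lemma:rigid} applies.

  The letter $a_i$ occurs at least $d_k+6$ times in $U_{i,d_k}$.  Every
  letter other than $a_k$ occurs at most $d_k+5$ times in $U_{k,\ell}$.
  Therefore $f$ sends the occurrences of $a_i$ to occurrences of $a_k$.

  The only word of length at least $2$ in $U_{k,\ell}$ is $v_k$, so $f$
  maps $v_i$ onto an interval of $v_k$.  This implies $d_i \leq d_k$.
  The two ends of that interval are occurrences of $a_k$ at distance
  $d_i$, so $d_i > d_{k-1}$ by \eqref{eq:far}.  Since the sequence
  ${(d_k)}_{k \in \nat}$ is strictly increasing, $i=k$.
\end{proof}

\begin{example}
  \label{exa:power}
  For power graphs, we may identify each letter with its level.  The
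  same argument works with $a_k \eqdef k$ and with $v_k$ the factor at
  positions $2^k$ to $3 \cdot 2^k$, since \eqref{eq:far} holds for this
  choice.  The first two factors are $v_1 = 10201$ and
  $v_2 = 201030102$.
\end{example}

Corollary~\ref{corl:wqo}, Proposition~\ref{prop:antichain} and
Fact~\ref{fact:bqo}~(2) give our main result.

\begin{theorem}
  \label{thm:main}
  For every ruler word $w$, the hereditary class $\Cl_w$ is wqo and not
  bqo.  It has infinitely many pairwise incomparable hereditary
  subclasses, and all its proper hereditary subclasses are bqo.

  In particular, this holds for the hereditary closure of the power
  graphs.
\end{theorem}

Hence each $\Cl_w$ is minimal among the hereditary classes that are not
bqo.  There are as many such minimal classes as there can be.

\begin{corollary}
  \label{corl:continuum}
  There are $2^{\aleph_0}$ pairwise incomparable classes of the form
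  $\Cl_w$.
\end{corollary}
\begin{proof}
  For a ruler word $w$, let $D (w)$ be the set of distances between two
  successive occurrences of a same letter.  If $d \in D (w)$, then there
  is a factor $v$ of length $d+1$ whose first letter occurs again at the
  end and nowhere else.  If also $\Cl_w = \Cl_{w'}$, then $G ((v)^+)$ is
  the graph of a family of factors of $w'$.  The proof of
  Lemma~\ref{lemma:rigid} does not require the two families to come from
  the same word, and shows that $d \in D (w')$.  Hence $\Cl_w$
  determines $D (w)$.

  Given any sequence ${(p_j)}_{j \in \nat}$ with values in $\{1, 3\}$,
  let $c_j (k) \eqdef k \bmod p_j$ in Example~\ref{exa:toeplitz}.  Then
  $D (w) = \{2^{j+1} p_j \mid j \in \nat\}$, and this set determines the
  sequence.  The resulting classes are therefore distinct.  They are
  incomparable, since they are all minimal.
\end{proof}

\section{The stature of $\Cl_w$}
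\label{sec:stature}

The upper bound comes from our cofinal family.

\begin{proposition}
  \label{prop:ubound}
  For every ruler word $w$, $||\Cl_w|| \leq \omega^{\omega^\omega}$.
\end{proposition}
\begin{proof}
  By Fact~\ref{fact:stature}~(2) and Lemma~\ref{lemma:cofinal},
  $||\Cl_w|| \leq \sup_{m \geq 1} (||\Cl_{w,m}||+1)$.  We apply
  Proposition~\ref{prop:bounded}.
\end{proof}

For the lower bound, we show that both layers of multisets in the proof
of Proposition~\ref{prop:bounded} are really present.

\begin{proposition}
  \label{prop:lbound}
  For every ruler word $w$ and every $n \geq 1$,
  $||\Cl_w|| \geq \omega^{\omega^n}$.
\end{proposition}
\begin{proof}
  By (R3), every occurrence of a letter outside $\Sigma_n$ is followed
  by $n$ letters from $\Sigma_n$.  Since $\Sigma_n$ is finite, there are
  a word $u = u_1 \cdots u_n$ and an infinite set $\Gamma$ of letters
  such that $a u$ is a factor for every $a \in \Gamma$.  We fix a factor
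  $z$ of length $n+2$ that begins with $u$, and we remove the letters of
  $z$ from $\Gamma$.

  Let $X$ be the chain $1 < \cdots < n$.  Given
  $M \in (X^\circledast)^\circledast$, with elements
  $\mu_1, \ldots, \mu_r$, we choose distinct letters
  $b_1, \ldots, b_r \in \Gamma$.  We form the family $V_M$ that consists
  of:
  \begin{itemize}
  \item the word $z$;
  \item the one-letter words $b_1, \ldots, b_r$;
  \item a copy of $b_s u_1 \cdots u_j$ for each $s$ and each occurrence
    of $j$ in $\mu_s$.
  \end{itemize}
  We claim that $G (V_M^+) \leq G (V_{M'}^+)$ implies $M \leq M'$.  Let
  $f$ be an embedding, and mark the data of $M'$ with primes.  We use
  Lemma~\ref{lemma:rigid} throughout.

  In both families, $z$ is the only word of length at least $n+2$, so
  $f$ maps $z$ onto $z$.  The injective map on letters induced by $f$
  therefore permutes the letters of $z$, which include those of $u$.  It
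  must then send each $b_s$ to some $b'_{\sigma (s)}$, where $\sigma$ is
  injective.

  A copy of $b_s u_1 \cdots u_j$ is mapped into a word of length at
  least $j+1 \geq 2$ that contains $b'_{\sigma (s)}$.  That word is a
  copy of $b'_{\sigma (s)} u_1 \cdots u_{j'}$, where $j' \geq j$.  It
  contains $b'_{\sigma (s)}$ only once, so it cannot receive two
  different words that start with $b_s$.  It follows that
  $\mu_s \leq \mu'_{\sigma (s)}$ for every $s$, and the claim is proved.

  We apply Lemma~\ref{lemma:compare} with $c (M) \eqdef G (V_M^+)$ and
  with the identity map of $(X^\circledast)^\circledast$ as $g$.  This
  yields $||\Cl_w|| \geq ||(X^\circledast)^\circledast||$, and the
  latter equals $\omega^{\omega^n}$ by Fact~\ref{fact:stature}~(4).
\end{proof}

The two bounds meet when $n$ tends to infinity.

\begin{theorem}
  \label{thm:stature}
  For every ruler word $w$, the stature of $\Cl_w$, equivalently its
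  maximal order type, is $\omega^{\omega^\omega}$.
\end{theorem}

\section{Profiles}
\label{sec:profile}

While the stature of $\Cl_w$ does not depend on $w$, its profile does.

\subsection{An upper bound}

\begin{proposition}
  \label{prop:profile:ubound}
  For every ruler word $w$ and every $m \geq 1$, there is a constant $C$
  such that, for all $n \geq 1$,
  \[
    \varphi_{\Cl_{w,m}} (n) \leq C^n
    \qquad\text{and}\qquad
    \varphi_{\Cl_w} (n) \leq C^n n^{2n/m}.
  \]
\end{proposition}
\begin{proof}
  As before, a letter is high if it is not in $\Sigma_m$.  Let $U$ be a
  family with $n$ positions in total.  We number its high letters
  $1, \ldots, h$, where $h \leq n$.  We call a word of $U$ \emph{heavy}
  if it has $r \geq 2$ positions with high letters.  By (R3), its length
  is then more than $(r-1) m \geq rm/2$.  The heavy words therefore
  contain at most $2n/m$ such positions altogether.

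  We write down a string as follows, ending each word with a comma and
  replacing every high letter with $*$.  We first list the words without
  a high letter.  Then, for each of the high letters in turn, we write a
  semicolon, followed by the non-heavy words that contain that letter.
  Finally we write a colon, followed by the heavy words.  This string
  has length at most $3n+1$, on a finite alphabet that only depends on
  $\Sigma_m$.  There are at most $C^n$ such strings, for a suitable
  constant $C$.

  The graph $G (U)$ is determined by that string and by the numbers of
  the letters hidden behind the stars of the heavy words.  Given the
  string, there are at most $n^{2n/m}$ choices for those numbers.  If
  all the words of $U$ have length at most $m$, then none is heavy, and
  the string suffices.
\end{proof}

\subsection{The upper bound is tight}

Since $m$ is arbitrary, $\varphi_{\Cl_w} (n) \leq (n!)^{o (1)}$.  The
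exponent can tend to $0$ as slowly as one wishes.  The reason is that
(R3) constrains the distances between rare letters, but not the order in
which those letters appear.

\begin{proposition}
  \label{prop:profile:lbound}
  For every sequence of positive reals $\varepsilon_n$ that tends to
  $0$, there is a ruler word $w$ such that
  $\varphi_{\Cl_w} (n) \geq (n!)^{\varepsilon_n}$ for all $n$ large
  enough.
\end{proposition}
\begin{proof}
  For each fixed $j$, the ratio
  $\log (\lfloor n/2^{j+5} \rfloor !) / \log (n!)$ tends to $2^{-j-5}$.
  We can therefore find integers $n_0 < n_1 < \cdots$ such that
  $n_j \geq 2^{j+5}$ and
  \begin{equation}
    \label{eq:nj}
    \lfloor n/2^{j+5} \rfloor ! \geq 2 \, (n!)^{\varepsilon_n}
    \qquad\text{for all } n \geq n_j.
  \end{equation}
  Let $c_j$ be a periodic sequence whose period is a concatenation of
  all the words of length $n_{j+1}$ on $\{1, \ldots, n_{j+1}\}$.  Let
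  $w$ be the ruler word given by Example~\ref{exa:toeplitz}.

  Let $n \geq n_0$, let $j$ be such that $n_j \leq n < n_{j+1}$, and let
  $s \eqdef \lfloor n/2^{j+5} \rfloor \geq 1$.  For each permutation
  $\pi$ of $\{1, \ldots, s\}$, the word
  $1 \cdots s \, \pi (1) \cdots \pi (s)$ occurs in $c_j$, say as
  $c_j (k) \cdots c_j (k+2s-1)$.  Let $v_\pi$ be the factor of $w$ at
  positions $2^{j+1} k + 1$ to $2^{j+1} (k+2s)$.  Its length is
  $2^{j+2} s \leq n/8$.  Its letters at positions $2^j (2r+1)$, for
  $0 \leq r < 2s$, are
  \[
    (j, 1), \ldots, (j, s), (j, \pi (1)), \ldots, (j, \pi (s)).
  \]
  Let the \emph{pattern} of a word be the equivalence relation on its
  positions given by equality of letters.  We have just seen that the
  pattern of $v_\pi$ determines $\pi$.

  The family $(v_\pi)^+$ has at most $5n/8$ positions.  We extend it to
  a padded family $U_\pi$ with exactly $n$ positions, by adding
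  one-letter words equal to the first letter of $v_\pi$.  The only word
  of length at least $2$ in $U_\pi$ is $v_\pi$.  If $G (U_\pi)$ and
  $G (U_{\pi'})$ are isomorphic, then by Lemma~\ref{lemma:rigid} the
  pattern of $v_\pi$ is that of $v_{\pi'}$ or that of its mirror image.
  Hence at most two permutations give rise to the same graph, and
  $\varphi_{\Cl_w} (n) \geq s!/2$.  We conclude by \eqref{eq:nj}.
\end{proof}

We collect Propositions~\ref{prop:profile:ubound}
and~\ref{prop:profile:lbound}, using Lemma~\ref{lemma:cofinal} to deal
with proper subclasses.

\begin{theorem}
  \label{thm:profile}
  For every sequence of positive reals $\varepsilon_n$ that tends to
  $0$, there is a countable graph whose finite induced subgraphs form a
  wqo class $\Cl$ with $\varphi_\Cl (n) \geq (n!)^{\varepsilon_n}$ for
  all $n$ large enough.  One can take $\Cl = \Cl_w$ for a ruler word
  $w$.

  Conversely, for every ruler word $w$, the profile of $\Cl_w$ is at
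  most $(n!)^{o (1)}$, and the profile of each of its proper hereditary
  subclasses is bounded by an exponential.
\end{theorem}

The following strengthens the theorem of \cite{LRZ} that wqo does not
imply bounded clique-width, since classes of bounded clique-width have
bounded twin-width.

\begin{corollary}
  \label{corl:tww}
  There is a wqo hereditary class of finite graphs whose profile is not
  bounded by any exponential, and whose twin-width is unbounded.
\end{corollary}
\begin{proof}
  We take $\varepsilon_n \eqdef 1/\sqrt{\log (n+2)}$ in
  Theorem~\ref{thm:profile}.  Then $\log \varphi_\Cl (n) / n$ tends to
  infinity.  By a theorem of Bonnet, Ne\v set\v ril, Ossona de Mendez,
  Siebertz and Thomass\'e \cite{BNOST}, a class of bounded twin-width
  has at most $2^{O (n)}$ non-isomorphic members with $n$ vertices.
\end{proof}

\section{Bipartite graphs and posets}
\label{sec:bip}

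The graphs of $\Cl_w$ contain large cliques.  These can be traded for
complete bipartite graphs.

Every positive integer $i$ can be written uniquely as $3^j (3k+e)$ with
$e \in \{1, 2\}$, and we let $w_i \eqdef (j, e)$.  One checks as in
Example~\ref{exa:toeplitz} that $w$ is a ruler word.  In this section,
each position of a factor remembers its parity in $w$, in addition to its
letter.  Translation by $3^{j+1}$ preserves all the letters $(j', e)$
with $j' \leq j$, and changes parities.  It follows that each letter
occurs with both parities, and that (R2) also holds for factors with
parities.

Given a family $U$, let $B (U)$ be the bipartite graph obtained from
$G (U)$ by deleting the edges between vertices of the same parity.  Let
$P (U)$ be the poset on the same vertices in which $x < y$ if and only if
$x$ is even and adjacent to $y$ in $B (U)$.  We redefine $U^+$ by adding
five even copies and five odd copies of each letter of $U$, and we now
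call a family padded if each of its letters occurs at least five times
with each parity.

\begin{lemma}
  \label{lemma:rigid:bip}
  If $U$ is padded, then every embedding of $B (U)$ into $B (U')$
  satisfies both conclusions of Lemma~\ref{lemma:rigid}.
\end{lemma}
\begin{proof}
  In the bipartite graph of any family, consider a complete bipartite
  subgraph with at least five vertices on each side.  Given two vertices
  on the same side, at most four vertices are consecutive to one of
  them.  Hence some vertex on the other side is consecutive to neither,
  and has the same letter as both.  It follows that all the vertices of
  the subgraph carry the same letter.

  The occurrences of a letter of $U$ induce such a subgraph in $B (U)$,
  so their images share a letter.  Assume that two different letters of
  $U$ are sent to the same letter.  The occurrences of the latter induce
  a complete bipartite graph in $B (U')$.  The occurrences of the former
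  two then induce a complete bipartite graph in $B (U)$, with at least
  five vertices on each side, and this contradicts the previous
  paragraph.  This proves the first conclusion.  The second one follows
  as in Lemma~\ref{lemma:rigid}.
\end{proof}

\begin{theorem}
  \label{thm:bip}
  The graphs $B (U)$ form a hereditary class of bipartite graphs that is
  wqo and not bqo.  The posets $P (U)$ form a hereditary class of posets
  of height at most two that is wqo and not bqo under order embeddings.
\end{theorem}
\begin{proof}
  Both classes are hereditary, since deleting a vertex from a family
  yields a family.  Lemma~\ref{lemma:families} and
  Lemma~\ref{lemma:cofinal} hold for factors with parities, with the
  same proofs.  In the proof of Proposition~\ref{prop:bounded}, we let
  the words in the two finite sets record the parity of each position;
  those sets remain finite.  All the embeddings built in those proofs
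  then preserve parities, so they are embeddings of the corresponding
  bipartite graphs and posets.  As in Corollary~\ref{corl:wqo}, both
  classes are wqo.

  We define $U_{k,\ell}$ as in Section~\ref{sec:irred}, using the new
  meaning of $(v_k)^+$ and taking the $\ell$ additional copies of $a_k$
  to be even.  The letter $a_i$ occurs at least $d_k+12$ times in
  $U_{i,d_k}$, and every letter other than $a_k$ occurs at most $d_k+11$
  times in $U_{k,\ell}$.  With these counts, and with
  Lemma~\ref{lemma:rigid:bip} in place of Lemma~\ref{lemma:rigid}, the
  proof of Proposition~\ref{prop:antichain} shows that $B (U_{i,d_k})$
  embeds in no $B (U_{k,\ell})$ when $i \neq k$.  An order embedding of
  $P (U)$ into $P (U')$ is an embedding of $B (U)$ into $B (U')$, so the
  same holds for the posets.  Each of the two classes therefore has an
  infinite antichain of irreducible closed subsets, and is not bqo.
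\end{proof}

\section{Conclusion and Open Problems}
\label{sec:conc}

For hereditary classes of finite graphs, being wqo implies neither being
bqo nor having an exponentially bounded profile.  Both failures can
occur in a class all of whose proper hereditary subclasses have both
properties; see Table~\ref{tab:summary}.

\begin{table}[ht]
  \centering\small
  \begin{tabular}{llll}
    \hline
    & Proper closed subsets & $\Cl_w$ & \\
    \hline\hline
    wqo & yes & yes & Cor.~\ref{corl:wqo} \\
    bqo & yes & no & Thm.~\ref{thm:main} \\
    Stature & $< \omega^{\omega^\omega}$ & $\omega^{\omega^\omega}$
      & Prop.~\ref{prop:bounded}, Thm.~\ref{thm:stature} \\
    Profile & $\leq 2^{O (n)}$ & $\leq (n!)^{o (1)}$, tight
      & Thm.~\ref{thm:profile} \\
    \hline
  \end{tabular}
  \caption{The class $\Cl_w$ and its proper hereditary subclasses}
  \label{tab:summary}
\end{table}

Our arguments do not decide the following questions.
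\begin{enumerate}
\item Our classes fail the first test for being bqo, since their
  hereditary subclasses are not wqo.  Is there a hereditary class of
  finite graphs whose hereditary subclasses are wqo under inclusion, and
  which is still not bqo?
\item Does wqo imply bqo for permutation classes, for hereditary classes
  of bounded clique-width, or for classes defined by finitely many
  forbidden induced subgraphs?
\item Is $\omega^{\omega^\omega}$ the least stature of a wqo hereditary
  class of finite graphs that is not bqo?
\item By Theorem~\ref{thm:stature} and \cite[Proposition~4.5]{GLL}, the
  ordinal rank of the poset $\Sober \Cl_w$ is at least
  $\omega^\omega+1$.  Is that its exact value?
\item Is the profile of every wqo hereditary class of finite graphs at
  most $(n!)^{o (1)}$?  By Theorem~\ref{thm:profile}, no better general
  bound is possible.
\end{enumerate}

\end{document}
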